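\documentclass{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\V}{\mathrm{V}}
\newcommand{\E}{\mathcal{E}}

\begin{document}
\title{Curvature of collapsed Ricci flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the $\varepsilon$-regularity conjecture of Cheeger and Tian for
Ricci flows with bounded scalar curvature on closed four dimensional
manifolds. If the integral of $|\Rm|^2$ over one ball at one time is at
most $24\pi^2-\delta$, then the curvature is bounded on a smaller parabolic
ball. No lower bound on volume is assumed. The proof rests on a two-sided
pseudolocality theorem for collapsed flows of any dimension. We also bound
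the local $L^2$ norm of curvature by the local topology, and show that an
immortal flow with scalar curvature $O(1/t)$ has curvature $O(1/t)$ outside
at most $\frac43\chi(M)$ small balls.
\end{abstract}

\maketitle

The subject of this paper is the Ricci flow
\begin{equation*}
\partial_t g=-2\,\Ric
\end{equation*}
when no lower bound for the volume of balls is available. By Perelman
\cite{P}, a flow on a closed manifold does not collapse in finite time. His
bound depends on the initial metric and on the elapsed time, however, and
collapse does occur along sequences of flows and as $t\to\infty$. Most of
the regularity theory of the flow does not apply there. In what follows,
$S$ is the scalar curvature, $|\Rm|^2=R_{ijkl}R^{ijkl}$, and $B_t(p,r)$ is a
geodesic ball of $g(t)$.

For Einstein metrics in dimension four, Cheeger and Tian \cite{CT} found
that the volume is irrelevant. They proved that there are universal
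constants $\varepsilon$ and $c$ such that, if $\Ric=\lambda g$ with
$|\lambda|\le 3r^{-2}$, then
\begin{equation}
\int_{B(p,r)}|\Rm|^2\le\varepsilon\quad\text{implies}\quad
\sup_{B(p,r/2)}|\Rm|\le c\,r^{-2}. \label{CT}
\end{equation}
They conjectured similar results for Einstein metrics of higher dimension,
and for critical metrics, shrinking solitons and Ricci flows of dimension
four. Ge and Jiang \cite{GJ} disproved the first two conjectures and proved
the third. For Ricci flows with bounded scalar curvature on a closed
manifold, they obtained a curvature bound, depending on the diameter, when
the integral of $|\Rm|^2$ over the \emph{whole} manifold is small. They
reduced the local statement to a backward pseudolocality estimate for
collapsed flows. To our knowledge, both have remained open. Our first result
settles the conjecture in this setting, with an explicit $\varepsilon$.

\begin{theorem}
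\label{Main}For each $\delta>0$ there is a constant $C=C(\delta)$ with the
following property. Let $(M,g(t))$, $-r^2\le t\le0$, be a Ricci flow on a
closed four dimensional manifold with $|S|\le r^{-2}$. If, at time $t=0$,
\begin{equation*}
\int_{B_0(p,r)}|\Rm|^2\le 24\pi^2-\delta,
\end{equation*}
then
\begin{equation*}
|\Rm|\le C\,r^{-2}\quad\text{on }B_0(p,r/2)\times[-r^2/C,0].
\end{equation*}
\end{theorem}

As in \cite{GJ}, the bound on $S$ is assumed on all of $M$. Some bound of
this kind is necessary. Indeed, consider the product of a round two-sphere
of squared radius $2(\eta-t)$ with a flat torus of area $\eta^2$. At $t=0$,
its curvature is of order $\eta^{-1}$, while $\int_M|\Rm|^2$ is of order
$\eta$. The number $24\pi^2$ comes from the quotient of the Eguchi--Hanson
metric on $T^*\mathbb{RP}^2$. It cannot be increased, as explained at the
end of Section \ref{SecReg}.

Our second result contains the estimate asked for in \cite{GJ}. It holds in
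every dimension and in both directions of time.

\begin{theorem}
\label{Pseudo}There is a constant $\theta=\theta(n)>0$ with the following
property. Let $(M,g(t))$, $-r^2\le t\le T$, where $T\ge0$, be a Ricci flow
on a closed $n$ dimensional manifold with $|S|\le r^{-2}$. If
$|\Rm|\le r^{-2}$ on $B_0(p,r)$ at time $t=0$, then
\begin{equation*}
|\Rm|\le(\theta r)^{-2}\quad\text{on }B_0(p,\theta r)
\end{equation*}
at all times $t\le T$ with $|t|\le(\theta r)^2$.
\end{theorem}

With constants depending on a noncollapsing assumption, backward
pseudolocality is due to Chen and Wang \cite{CW} for K\"ahler--Ricci flows
on Fano manifolds and to Bamler and Zhang \cite{BZ} for flows with bounded
scalar curvature. Bamler \cite{B2} later removed the bound on $S$, but kept
a lower bound on volume.

When the integral of $|\Rm|^2$ is not small, we can still bound it by
topology. For an open set $U$, let $\beta(U)$ be the rank of the natural map
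$H^2_c(U;\mathbb{R})\to H^2(U;\mathbb{R})$. If $U$ is oriented, this is the
rank of its intersection form. It is monotone under inclusion and is at most
$b_2(U)$.

\begin{theorem}
\label{Energy}Let $(M,g(t))$, $-r^2\le t\le0$, be a Ricci flow on a closed
four dimensional manifold with $|S|\le r^{-2}$, and let
$\beta=\beta(B_0(p,r))$. Then, at time $t=0$,
\begin{equation*}
\frac1{32\pi^2}\int_{B_0(p,r/2)}|\Rm|^2\le\beta+c\,(1+\beta)^{3/4}
\end{equation*}
for a universal constant $c$.
\end{theorem}

The $L^2$ estimates of Bamler and Zhang \cite{BZ} and of Simon \cite{Si}
depend on global data of the flow. For complete Ricci flat four-manifolds,
Ozuch \cite{O} has recently proved that $\int|\Rm|^2$ is finite exactly when
$b_2$ is finite, with a quantitative bound. Theorem \ref{Energy} is a local
counterpart of his result for flows, and we claim nothing new for Ricci flat
metrics.

Finally, we apply Theorem \ref{Main} to flows that exist for all time.

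\begin{theorem}
\label{Immortal}Let $(M,g(t))$, $t\ge0$, be a Ricci flow on a closed four
dimensional manifold with $S\le A/t$. For each $\eta>0$ there is a constant
$C=C(A,\eta,\chi(M))$ such that, for all sufficiently large $t$,
\begin{equation*}
|\Rm|\le C/t
\end{equation*}
outside the union of at most $\frac43\chi(M)$ balls of radius $\eta\sqrt t$.
In particular, if $\chi(M)=0$, this bound holds on all of $M$.
\end{theorem}

Two of our steps resemble the argument by which Munteanu and Wang \cite{MW} proved
that $|\Rm|\le c\,S$ on four dimensional shrinking solitons with bounded
scalar curvature. They use that a level set of the potential function is
three dimensional, hence governed by its Ricci tensor, and they bound $\Ric$
through a quotient of $|\Ric|^2$ by a power of $S$. We use such a quotient in
Lemma \ref{Ricci}, and we work with two auxiliary functions. The first is a solution of
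the heat equation starting from a distance function. It localizes the
quotient estimate and gives Theorem \ref{Pseudo}. The second is a function
adapted to the curvature scale. The Gauss equation bounds the Ricci tensor
of its level sets, and in dimension three this bounds all their Betti
numbers. These level sets give Theorem \ref{Energy} and the value $24\pi^2$.

We also rely on other earlier work. The outline of Sections \ref{SecDist}
and \ref{SecCurv} is that of \cite{BZ}, with noncollapsing replaced by
Bamler's estimates for the Nash entropy \cite{B1}. Those estimates were
applied to collapsing K\"ahler--Ricci flows by Jian and Song \cite{JS}. The
passage from Theorem \ref{Pseudo} to $\varepsilon$-regularity was proposed
in \cite{GJ}, and uses the version of (\ref{CT}) for bounded Ricci curvature
from \cite{CT,L}.

\section{Distance estimates}\label{SecDist}

The aim of this section is to control the change of distances by constants
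that depend only on the dimension. Here and in the next section,
$(M^n,g(t))$ is a Ricci flow on a closed connected manifold with
\begin{equation}
|S|\le1\quad\text{on }M\times[-1,T],\qquad T\ge0. \label{S}
\end{equation}
We write $d_t$ and $\V_t$ for the distance and volume of $g(t)$, and
$\Box=\partial_t-\Delta$. The letter $c$ denotes positive constants
depending only on $n$. We also fix $L=4(n+3)$.

Let $K(x,t;y,s)$ be the heat kernel of the flow. The pointed Nash entropy is
\begin{equation*}
\mathcal{N}_{x,t}(\tau)=-\int_M(K\ln K)(x,t;\cdot,t-\tau)\,d\V_{t-\tau}
-\frac n2\ln(4\pi\tau)-\frac n2 .
\end{equation*}
It is nonincreasing in $\tau$. We need the following results of Bamler
\cite[Theorems 5.9, 6.1 and 8.1]{B1}, stated under (\ref{S}). For fixed $s$,
the function $N(x,t)=\mathcal{N}_{x,t}(t-s)$ satisfies
\begin{equation}
|\nabla N|^2\le\frac n{2(t-s)}+1,\qquad \Box N\ge-\frac n{2(t-s)}.
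\label{N}
\end{equation}
For $0<r\le1$, $t-r^2\ge-1$ and $A\ge1$,
\begin{equation}
\begin{split}
\V_t(B_t(x,r))&\ge c^{-1}r^n\exp\mathcal{N}_{x,t}(r^2),\\
\V_t(B_t(x,Ar))&\le c\,e^{cA^2}r^n\exp\mathcal{N}_{x,t}(r^2).
\end{split}\label{V}
\end{equation}
We have no lower bound for the entropy, but it will cancel from all our
estimates. For example, its monotonicity and (\ref{V}) give
\begin{equation}
\V_0(B_0(x,2r))\le c\,(r/\rho)^n\,\V_0(B_0(x,\rho))
\quad\text{for }0<\rho\le r\le1. \label{doubling}
\end{equation}

The next lemma is a variant of an estimate in \cite{BZ}.

\begin{lemma}
\label{Heat}Let $u$ solve $\Box u=0$ for $t>s$, with initial value
$u(\cdot,s)$ that is $1$-Lipschitz for $g(s)$. Then, for $0<t-s\le1$,
\begin{equation*}
|\nabla u|\le1,\qquad|\partial_tu|\le\frac{n+3}{\sqrt{t-s}},\qquad
|u(\cdot,t)-u(\cdot,s)|\le\frac L2\sqrt{t-s}.
\end{equation*}
\end{lemma}

\begin{proof}
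By approximation, we may assume that the initial value is smooth. Along the
flow,
\begin{equation*}
\Box|\nabla u|^2=-2|\nabla^2u|^2,\qquad
\Box\Delta u=2\langle\Ric,\nabla^2u\rangle,\qquad \Box S=2|\Ric|^2.
\end{equation*}
The first identity gives $|\nabla u|\le1$. For a constant $\alpha\ge1$ and
either sign, set
\begin{equation*}
Z=\pm\Delta u+\alpha|\nabla u|^2-\alpha^{-1}S-2\alpha.
\end{equation*}
Then $Z\le\pm\Delta u\le Z+3\alpha$, and
\begin{equation*}
\Box Z\le2|\Ric||\nabla^2u|-2\alpha|\nabla^2u|^2-2\alpha^{-1}|\Ric|^2
\le-\alpha|\nabla^2u|^2\le-\frac\alpha nZ_+^2 .
\end{equation*}
By the maximum principle, $Z\le n/(\alpha(t-s))$. At a given time $t$ we use
this with $\alpha=(t-s)^{-1/2}$ and obtain the second estimate. The third
follows by integration.
\end{proof}

Applying the lemma to $u(\cdot,s)=d_s(x,\cdot)$, we find that
\begin{equation}
d_s(x,y)\le u(y,t)-u(x,t)+L\sqrt{t-s}\le d_t(x,y)+L\sqrt{t-s}
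\label{shrink}
\end{equation}
for $0\le t-s\le1$. So distances cannot shrink quickly. We now show that
they cannot grow quickly either.

\begin{proposition}
\label{Dist}Let $0<r\le\frac12$ and $-\frac12\le s\le t\le s+r^2$. If
$d_s(x,y)\le r$, then $d_t(x,y)\le c\,r$.
\end{proposition}

\begin{proof}
Let $N(z,t')=\mathcal{N}_{z,t'}(t'-s+r^2)$ for $s\le t'\le t$. By (\ref{N}),
$\Box N\ge-n/(2r^2)$, and $N(\cdot,s)$ has Lipschitz constant at most $c/r$.
Let $u$ be the solution of the heat equation that equals $N$ at time $s$.
The maximum principle and Lemma \ref{Heat} give
\begin{equation*}
\mathcal{N}_{z,t}(r^2)\ge N(z,t)\ge u(z,t)-\frac n2\ge N(z,s)-c
=\mathcal{N}_{z,s}(r^2)-c.
\end{equation*}
Hence, by (\ref{V}), for every $z\in M$,
\begin{equation}
\V_t(B_t(z,r))\ge c^{-1}\,\V_s(B_s(z,(L+3)r)). \label{compare}
\end{equation}

Suppose that $d_t(x,y)\ge2mr$ for an integer $m$. On a minimizing
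$g(s)$-geodesic from $x$ to $y$, choose points $z_0,\dots,z_m$ with
$d_t(x,z_j)=2jr$. The balls $B_t(z_j,r)$ are disjoint. Let
$U=B_s(x,(L+2)r)$. By (\ref{shrink}),
\begin{equation*}
B_t(z_j,r)\subset U\subset B_s(z_j,(L+3)r).
\end{equation*}
Summing (\ref{compare}) over these points, we get
$(m+1)\V_s(U)\le c\,\V_t(U)$. On the other hand, $\V_t(U)\le e\,\V_s(U)$ by
(\ref{S}). Therefore $m\le c$.
\end{proof}

\section{Curvature estimates}\label{SecCurv}

We now prove Theorem \ref{Pseudo}, still assuming (\ref{S}). The first step
is that the Ricci tensor is much smaller than scaling would suggest. This
fact is due to Wang \cite{W}; see also \cite{BZ}. We derive it from the
quotient used in \cite{MW} and \cite{Si}, which goes back to Hamilton
\cite{H}. The proof shows that volume plays no role.

\begin{lemma}
\label{Ricci}Let $0<\rho\le1$ and $t-\rho^2\ge-1$. If $|\Rm|\le\rho^{-2}$ on
$B_t(x,\rho)\times[t-\rho^2,t]$, then at $(x,t)$ we have
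\begin{equation*}
|\nabla^k\Rm|\le c_k\,\rho^{-2-k},\qquad|\Ric|\le c\,\rho^{-1},\qquad
\left|\partial_t|\Rm|^2\right|\le c\,\rho^{-5}.
\end{equation*}
\end{lemma}

\begin{proof}
Rescale and translate time, so that $|\Rm|\le1$ and $|S|\le\rho^2$ on
$B_0(x,1)\times[-1,0]$. Shi's local estimates \cite{Sh} bound all
derivatives of curvature on $B_0(x,\frac12)\times[-\frac12,0]$. This proves
the first claim. Now pull the flow back, by the exponential map of $g(0)$ at
$x$, to a Euclidean ball $D$ of small fixed radius. On
$D\times[-\frac12,0]$, the metrics are uniformly equivalent to the Euclidean
one, and all derivatives of their coefficients are bounded.

Let $P=S+2\rho^2$ and $w=|\Ric|^2/P$, so that $\rho^2\le P\le3\rho^2$. Since
$\Box P=2|\Ric|^2$ and
$\Box|\Ric|^2\le-2|\nabla\Ric|^2+c\,|\Rm||\Ric|^2$, we have
\begin{equation*}
\Box w\le-\frac2P\left|\nabla\Ric-\nabla\ln P\otimes\Ric\right|^2-2w^2+c\,w
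\le-2w^2+c\,w.
\end{equation*}
Let $\phi$ be a fixed cut-off function on $D\times[-\frac12,0]$ that
vanishes near the parabolic boundary and equals $1$ on a smaller cylinder
$D'\times[-\frac14,0]$. At a positive maximum of $\phi^2w$, we have
$\phi\nabla w=-2w\nabla\phi$, and hence
\begin{equation*}
0\le\Box(\phi^2w)\le-2\phi^2w^2+c\,w.
\end{equation*}
Thus $\phi^2w\le c$, and $|\Ric|\le c\,\rho$ on the smaller cylinder.

The Ricci tensor solves the linear system $\Box\Ric=\Rm*\Ric$, whose
coefficients have bounded derivatives. Interior estimates give
$|\nabla^2\Ric|\le c\,\rho$ at $(x,0)$. By the variation formula for the
curvature,
\begin{equation*}
\left|\partial_t|\Rm|^2\right|\le
c\,|\Rm|\left(|\nabla^2\Ric|+|\Rm||\Ric|\right)\le c\,\rho
\end{equation*}
at this point. Scaling back proves the lemma.
\end{proof}

After rescaling, the case $r=1$ of the next result is Theorem \ref{Pseudo}.

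\begin{theorem}
\label{Pseudo1}Assume (\ref{S}), and let $0<r\le1$. If $|\Rm|\le r^{-2}$ on
$B_0(p,r)$ at time $0$, then $|\Rm|\le(\theta r)^{-2}$ on $B_0(p,\theta r)$
at all times $t\le T$ with $|t|\le(\theta r)^2$. Here $\theta>0$ depends
only on $n$.
\end{theorem}

\begin{proof}
Let $h=5\theta r$, where $\theta=\theta(n)$ will be taken small. Let $u\ge0$
solve the heat equation with initial value $d_s(p,\cdot)$ at time $s=-2h^2$.
On the time interval $J=[-h^2,\min(h^2,T)]$, Lemma \ref{Heat} gives
\begin{equation*}
|\nabla u|\le1,\qquad|\partial_tu|\le L/h,\qquad|u-d_s(p,\cdot)|\le Lh.
\end{equation*}
On $M\times J$ we define
\begin{equation*}
\psi=2Lh-u-\frac{4L}h|t|.
\end{equation*}
Then $\psi\le2Lh$ and $\psi(p,0)\ge Lh$. Also, $|t|<h^2/2$ wherever
$\psi>0$, and
\begin{equation}
|\nabla\psi|\le1,\qquad|\partial_t\psi|\le5L/h. \label{psi}
\end{equation}
Moreover, $\psi$ increases at a rate of at least $1/h$ as $t$ moves toward
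$0$ from either side.

If $\psi(x,0)>0$, then $d_s(p,x)\le3Lh$. Proposition \ref{Dist} then gives
$d_0(p,x)\le c\,h$. So, for small $\theta$, such a point lies in $B_0(p,r)$
and has $\psi(x,0)\le r$. It follows that
\begin{equation}
\psi_+^2\,|\Rm|\le1\quad\text{at }t=0. \label{initial}
\end{equation}

For $a\ge0$, let
\begin{equation*}
m(a)=\max_{M\times J}\,(\psi-a)_+^2\,|\Rm|.
\end{equation*}
We claim that $m(a)\ne2$. Suppose instead that $m(a)=2$, and let $(y,t)$ be
a maximum point. By (\ref{initial}), $t\ne0$. Put $\ell=\psi(y,t)-a$. Then
$0<\ell\le2Lh$ and $|\Rm|(y,t)=2\ell^{-2}$. The cylinder
\begin{equation*}
B_t(y,\ell/4)\times\left[t-\frac{\ell^2}{40L^2},\,t\right]
\end{equation*}
lies in $M\times J$. On it, $\psi-a\ge\ell/2$ by (\ref{psi}), and so
$|\Rm|\le8\ell^{-2}$. Lemma \ref{Ricci}, with $\rho^2=\ell^2/(40L^2)$,
yields
\begin{equation*}
\big|\partial_t|\Rm|\big|(y,t)\le c\,\ell^{-3},
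\end{equation*}
where $c$ is independent of $\theta$. Now differentiate $(\psi-a)^2|\Rm|$ at
$(y,t)$ in the time direction pointing toward $0$. As $(y,t)$ is a maximum
point,
\begin{equation*}
0\ge\frac{2\ell}h\cdot2\ell^{-2}-\ell^2\cdot c\,\ell^{-3}
=\frac1\ell\left(\frac4h-c\right).
\end{equation*}
This is false for small $\theta$, which proves the claim.

The function $m$ is continuous and $m(2Lh)=0$. Therefore $m(0)<2$. By
(\ref{psi}), we have $\psi\ge Lh/2$ on $B_0(p,Lh/4)$ whenever
$|t|\le h^2/20$. Hence $|\Rm|\le8(Lh)^{-2}$ there, and the theorem follows.
\end{proof}

We will use this result in the following form. Define the curvature scale at
time $0$ by
\begin{equation*}
\sigma(x)=\sup\left\{\rho\in(0,1]:\ |\Rm|(\cdot,0)\le\rho^{-2}
\text{ on }B_0(x,\rho)\right\}.
\end{equation*}
It is positive and $1$-Lipschitz. Theorem \ref{Pseudo1} and Lemma
\ref{Ricci} show that, at time $0$,
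\begin{equation}
|\nabla^k\Rm|\le c_k\,\sigma^{-2-k},\qquad|\Ric|\le c\,\sigma^{-1}
\quad\text{on }M. \label{scale}
\end{equation}

\section{Level sets}\label{SecLevel}

In this section we enclose a compact set by a level set whose geometry and
topology are both controlled. The construction is a version of the chopping
theorem of Cheeger and Gromov \cite{CG}. We give the proof because we also
need the Betti numbers of the boundary.

Let $(X,h)$ be a complete four dimensional manifold. Let $\sigma$ be any
positive $1$-Lipschitz function on $X$ such that
\begin{equation}
|\nabla^k\Rm|\le A_k\,\sigma^{-2-k}\quad\text{for all }k\ge0. \label{Ak}
\end{equation}
The constants in this section depend only on finitely many of the $A_k$.

Fix a small constant $0<a\le10^{-3}$. Choose a maximal family of disjoint
balls $B(x_i,r_i/4)$ with $r_i=a\,\sigma(x_i)$, and write
$\lambda B_i=B(x_i,\lambda r_i)$. The balls $B_i$ cover $X$. If $10B_i$
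meets $10B_j$, then $r_i\le2r_j$. By volume comparison in $100B_i$, each
ball $10B_i$ meets at most $C$ of the balls $10B_j$.

Let $D(\lambda)\subset\mathbb{R}^4$ be the ball of radius $\lambda$. The map
$\Phi_i(v)=\exp_{x_i}(r_iv)$ takes $D(\lambda)$ onto $\lambda B_i$. For
small $a$, it is a local diffeomorphism on $D(20)$. There the metric
$r_i^{-2}\Phi_i^*h$ is $C^2$ close to the Euclidean metric, and each of its
derivatives is uniformly bounded.

There are smooth functions $0\le\phi_i,\psi_i\le1$, supported in $2B_i$ and
$4B_i$ respectively, such that
\begin{equation*}
\phi_i=1\text{ on }B_i,\qquad\psi_i=1\text{ on }3B_i,\qquad
|\nabla^k\phi_i|+|\nabla^k\psi_i|\le C\,r_i^{-k}\quad(k\le5).
\end{equation*}
To obtain them, let $\xi$ be the characteristic function of $\frac32B_i$ or
of $\frac72B_i$, and take
$x\mapsto\int_{T_xX}\xi(\exp_x(r_iv))\,\zeta(v)\,dv$. Here $\zeta$ is a
radial mollifier supported in $|v|\le\frac1{10}$. After pulling back by
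$\Phi_i$, this is an integral operator whose kernel has uniformly bounded
derivatives.

\begin{proposition}
\label{Level}Let $K\subset X$ be compact. Let $I$ be the set of indices for
which $B_i$ meets $K$ and $2B_i\not\subset K$. Then there is a smooth
compact domain $\Omega$, with boundary $\Sigma$, such that
$K\subset\Omega\subset K\cup\bigcup_{i\in I}2B_i$,
\begin{equation}
\left|\chi(\Omega)-\frac1{32\pi^2}\int_\Omega
\left(|\Rm|^2-4|\Ric|^2+S^2\right)\right|
\le C\sum_{i\in I}\frac{\V(2B_i)}{r_i^4}\le C\,\#I, \label{GB}
\end{equation}
and
\begin{equation}
\sum_{k=0}^3b_k(\Sigma)\le C\,\#I. \label{Betti}
\end{equation}
\end{proposition}

\begin{proof}
Let $F_0$ be the sum of those $\phi_i$ for which $B_i$ meets $K$. Then
$F_0\ge1$ on $K$, and $F_0=0$ outside $K\cup\bigcup_{i\in I}2B_i$. We first
find a function $F=F_0+\sum_{i\in I}e_i\psi_i$, with constants $|e_i|\le1$,
such that $|F-F_0|\le\frac18$ and
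\begin{equation}
\left|F-\tfrac12\right|+r_i|\nabla F|\ge\kappa
\quad\text{on }2B_i,\quad i\in I. \label{trans}
\end{equation}
Here $\kappa\in(0,\frac12]$ is a uniform constant.

We use the following fact. Given $b,\eta>0$, there is $\kappa'>0$ such that,
whenever $\|G\|_{C^5(D(3))}\le b$, some constant $e\in[-\eta,\eta]$
satisfies $|G+e|+|dG|\ge\kappa'$ on $D(2)$. If not, a sequence of
counterexamples with $\kappa'\to0$ would subconverge in $C^4$ to a function
$G_\infty$. Sard's theorem holds for $C^4$ functions of four variables, so
$G_\infty$ has a regular value $-e\in(-\eta,\eta)$. Then
$|G_\infty+e|+|dG_\infty|$ has a positive minimum on $\overline{D(2)}$, a
contradiction.

Divide $I$ into $m\le C$ classes, so that the balls $4B_i$ in each class are
disjoint. We choose the $e_i$ one class at a time. All functions that arise
have pull-backs by the $\Phi_i$ that are uniformly bounded in $C^5$. If $i$
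belongs to class $l$, then step $l$ just adds the constant $e_i$ on $3B_i$.
So, for any $\eta_l>0$, we can choose $|e_i|\le\eta_l$ to achieve
(\ref{trans}) for this class, with a constant $\kappa_l$ that depends on
$\eta_l$. We take $\eta_l$ so small that step $l$ changes the function by at
most $1/(8m)$, and changes the left side of (\ref{trans}) for each earlier
class $l'$ by at most $\kappa_{l'}/(2m)$. After $m$ steps we obtain $F$.

For $|\tau-\frac12|\le\kappa/2$, let $\Omega=\{F\ge\tau\}$ and
$\Sigma=\{F=\tau\}$. Then $\Omega$ satisfies the required inclusions, and
$\Sigma\subset\bigcup_{i\in I}2B_i$. By (\ref{trans}), $\Sigma$ is smooth,
and its second fundamental form satisfies
\begin{equation}
|\mathrm{II}|\le\frac{|\nabla^2F|}{|\nabla F|}\le\frac C{r_i}
\quad\text{on }\Sigma\cap2B_i. \label{II}
\end{equation}
Since $|\nabla F|\le C/r_i$ on $2B_i$, the coarea formula allows us to fix
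$\tau$ so that
\begin{equation*}
\sum_{i\in I}r_i^{-3}\,\mathrm{Area}(\Sigma\cap2B_i)
\le C\sum_{i\in I}r_i^{-4}\,\V(2B_i).
\end{equation*}
The boundary integrand in the Gauss--Bonnet--Chern formula is at most
$C(|\Rm||\mathrm{II}|+|\mathrm{II}|^3)$ in absolute value, hence at most
$C\,r_i^{-3}$ on $\Sigma\cap2B_i$. This proves (\ref{GB}).

We turn to (\ref{Betti}). By the Gauss equation and (\ref{II}), we have
$|\Ric^\Sigma|\le C\,r_i^{-2}$ on $\Sigma\cap2B_i$. Let
$w=\sum_{i\in I}\psi_i/r_i$. For $i\in I$, this function is comparable to
$r_i^{-1}$ on $3B_i$, and $|\nabla^kw|\le C\,r_i^{-1-k}$ there for $k\le2$.
Using (\ref{II}) again to bound the intrinsic Hessian of $w$, we see that
the metric $\hat h=w^2h|_\Sigma$ satisfies
\begin{equation}
|\Ric(\hat h)|_{\hat h}\le C. \label{hat}
\end{equation}

Next, $(\Sigma,\hat h)$ is covered by at most $C\,\#I$ intrinsic unit balls.
Indeed, $G=F\circ\Phi_i$ is bounded in $C^2$, and $|dG|\ge C^{-1}$ on
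$\{G=\tau\}\cap D(2)$. By the implicit function theorem, there is a uniform
$\varrho>0$ with the following property. Any two points of this set at
distance at most $\varrho$ are joined in $\{G=\tau\}\cap D(3)$ by a curve
whose image has $\hat h$-length less than $1$. So $\Sigma\cap2B_i$ is
covered by $C\varrho^{-4}$ unit balls.

Since $\Sigma$ is three dimensional, the curvature term in the Bochner
formula for forms of every degree is determined by its Ricci tensor. Let $H$
be the scalar heat kernel of $\hat h$, and let $\Delta_k\ge0$ be its Hodge
Laplacian on $k$-forms. By (\ref{hat}), the domination of heat semigroups
\cite{HSU}, and the upper bound of Li and Yau \cite{LY},
\begin{equation*}
b_k(\Sigma)\le\mathrm{Tr}\,e^{-\Delta_k}\le C\int_\Sigma H(x,x,1)\,d\hat\V
\le C\int_\Sigma\frac{d\hat\V(x)}{\hat\V(\hat B(x,1))}.
\end{equation*}
By volume comparison, each unit ball contributes at most $C$ to the last
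integral. This proves (\ref{Betti}).
\end{proof}

\section{Regularity for small energy}\label{SecReg}

We can now prove Theorem \ref{Main}. Define the energy of a subset $U$ of a
four dimensional manifold by
\begin{equation*}
\E(U)=\frac1{32\pi^2}\int_U|\Rm|^2 .
\end{equation*}
We begin with a gap statement, which is probably known to experts.

\begin{lemma}
\label{Gap}If $X$ is a complete connected Ricci flat four dimensional
manifold that is not flat, then $\E(X)\ge\frac34$.
\end{lemma}

\begin{proof}
Suppose that $0<\E(X)<\frac34$. Then $X$ is noncompact, as otherwise
$\E(X)=\chi(X)$ would be an integer. Fix $o\in X$. By (\ref{CT}) and Shi's
estimates, (\ref{Ak}) holds with $\sigma=1+d(o,\cdot)$.

Assume first that $R^{-4}\V(B(o,R))\to0$ as $R\to\infty$. Apply Proposition
\ref{Level} to $K=\overline{B(o,R)}$. For $i\in I$, the radius $r_i$ is
comparable to $R$ and $2B_i\subset B(o,2R)$. So (\ref{GB}) gives
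\begin{equation*}
|\chi(\Omega)-\E(\Omega)|\le C\,R^{-4}\,\V(B(o,2R))\to0.
\end{equation*}
Again $\E(X)$ is an integer, a contradiction.

Hence $X$ has Euclidean volume growth, and $\pi_1(X)$ is finite \cite{A}.
Both $X$ and its universal cover have only one end. Otherwise the splitting
theorem would give a product of a line with a Ricci flat three-manifold,
which is flat. By \cite{BKN}, Euclidean volume growth and finite energy
imply that $X$ is asymptotically locally Euclidean. Thus $X$ is the interior
of a compact manifold $W$ with boundary $\mathbb{S}^3/\Gamma$, and the
Gauss--Bonnet--Chern formula reads
\begin{equation*}
\chi(W)=\E(X)+\frac1{|\Gamma|}.
\end{equation*}
This forces $\chi(W)=1$ and $|\Gamma|\in\{2,3\}$.

As the universal cover has one end, $\pi_1(\partial W)\to\pi_1(W)$ is onto.
So $W$ is orientable and $b_1(W)=0$. By duality, $b_3(W)=0$, and then
$\chi(W)=1$ gives $b_2(W)=0$. Thus $W$ is a rational homology ball. It is a
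standard consequence of Lefschetz duality that the order of
$H_1(\partial W;\mathbb{Z})$ is then a perfect square. But this order is $2$
or $3$.
\end{proof}

We also need the following result of Cheeger and Tian \cite{CT} and Li
\cite{L}, in the form stated in \cite[Section 3.2]{GJ}. For each $\eta>0$
there are constants $\varepsilon(\eta),\lambda(\eta)\in(0,1)$ with the
following property. If a unit ball $B(x,1)$ in a complete four dimensional
manifold has $|\Ric|\le3$ and $\E(B(x,1))\le\varepsilon(\eta)$, then
\begin{equation}
\frac{s^4}{\V(B(x,s))}\int_{B(x,s)}|\Rm|^2\le\eta
\quad\text{for some }s\in[\lambda(\eta),1]. \label{average}
\end{equation}

\begin{proof}[Proof of Theorem \ref{Main}]
We may assume that $r=1$. It is enough to bound $|\Rm|$ on $B_0(p,\frac34)$
at time $0$, since Theorem \ref{Pseudo1} then applies at each point of
$B_0(p,\frac12)$.

Suppose that, for some $\delta$, no such bound holds along a sequence of
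flows $(M_j,g_j(t),p_j)$. At time $0$, let $x_j$ be a maximum point of
$(1-d_0(p_j,\cdot))_+^2|\Rm|$, and set
\begin{equation*}
Q_j=|\Rm|(x_j),\qquad
R_j=\tfrac12\left(1-d_0(p_j,x_j)\right)Q_j^{1/2}.
\end{equation*}
Then $R_j\to\infty$ and $Q_j\to\infty$. From now on we use the metric
$h_j=Q_j\,g_j(0)$. It has $|\Rm|(x_j)=1$. On $B(x_j,R_j)$ we have
$|\Rm|\le4$, and the energy of this ball is at most
$\frac34-\delta/(32\pi^2)$. By (\ref{scale}),
\begin{equation}
|\nabla^k\Rm|\le c_k,\qquad|\Ric|\le c\,Q_j^{-1/2}
\quad\text{on }B(x_j,R_j-1). \label{blow}
\end{equation}
After passing to a subsequence, one of two cases occurs.

\textbf{Case 1.} Suppose that $\V(B(x_j,1))$ has a positive lower bound. By
(\ref{blow}), a subsequence of $(M_j,h_j,x_j)$ converges smoothly to a
complete Ricci flat manifold. The limit is not flat and has energy less than
$\frac34$. This contradicts Lemma \ref{Gap}.

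\textbf{Case 2.} Suppose that $\V(B(x_j,1))\to0$. Fix $\eta>0$ and let
$R=1/\lambda(\eta)$. By volume comparison, $\V(B(x_j,R))\to0$. As the
curvature is bounded, $\E(B(x_j,R))\to0$ as well. For large $j$, we also
have $|\Ric|\le3R^{-2}$ on this ball by (\ref{blow}). Applying
(\ref{average}) to $R^{-2}h_j$, we obtain $s\in[1,R]$ such that
\begin{equation*}
\frac{s^4}{\V(B(x_j,s))}\int_{B(x_j,s)}|\Rm|^2\le\eta.
\end{equation*}
On the other hand, (\ref{blow}) gives a universal $\rho\in(0,1)$ with
$|\Rm|\ge\frac12$ on $B(x_j,\rho)$. Since $|\Ric|\le3s^{-2}$ on $B(x_j,s)$,
volume comparison gives
\begin{equation*}
\V(B(x_j,s))\le c\,(s/\rho)^4\,\V(B(x_j,\rho))
\end{equation*}
with $c$ independent of $\eta$. Therefore $\eta\ge\rho^4/(4c)$, which is
false for small $\eta$. The theorem is proved.
\end{proof}

Let us indicate why $24\pi^2$ cannot be increased; this is not used
elsewhere. Let $E=\mathbb{C}/\mathbb{Z}[i]$. Multiplication by $i$ induces
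an involution of $(E\times E)/\{\pm1\}$, whose fixed set consists of four of
the sixteen singular points. Carry out the Kummer construction \cite{D}
equivariantly, placing the Eguchi--Hanson metrics at these four points so
that the involution acts freely. The quotients are Ricci flat Enriques
surfaces, hence static flows. As the gluing parameter tends to zero, the
curvature becomes unbounded near each of the four points. The energy of a
small fixed ball around such a point tends to $1-\frac14=\frac34$.

\section{Energy upper bound}

This section is devoted to Theorem \ref{Energy}. The point is that a typical
geodesic sphere meets only about $\E^{3/4}$ of the balls from Section
\ref{SecLevel}. The final iteration is modeled on the one in \cite{CT}.

\begin{proof}[Proof of Theorem \ref{Energy}]
We may assume that $r=1$ and that $M$ is connected. We work at time $0$ and
write $\E(s)=\E(B(p,s))$. Let $\frac12\le s<s'\le1$ and $\mu=s'-s$. We claim
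that
\begin{equation}
\E(s)\le\beta+c\,\mu^{-4}+c\,\mu^{-1}\E(s')^{3/4}. \label{iterate}
\end{equation}

By (\ref{scale}), the function $\sigma_\mu=\min(\sigma,\mu)$ satisfies
(\ref{Ak}) with universal constants. Take the balls $B_i$ of Section
\ref{SecLevel} for this function, so that
$r_i=a\,\sigma_\mu(x_i)\le10^{-3}\mu$. Let $J$ be the set of indices with
$x_i\in B(p,s+\mu/2)$. For $k\ge1$, let $n_k$ be the number of $i\in J$ with
\begin{equation*}
2^{-k-1}<\sigma_\mu(x_i)\le2^{-k}.
\end{equation*}
For $i\in J$, the balls $\frac14B_i$ are disjoint and lie in $B(p,1)$. So
(\ref{doubling}) gives $n_k\le c\,16^k$.

By Theorem \ref{Main}, there is a universal $\Lambda\ge2$ such that
$\E(B(x,\rho))\le\frac12$ and $\rho\le1$ imply $\sigma(x)>\rho/\Lambda$.
Suppose that $\Lambda2^{-k}\le\mu/2$. Then each index counted by $n_k$ has
$\sigma(x_i)\le2^{-k}$, and therefore
\begin{equation*}
\E\left(B(x_i,\Lambda2^{-k})\right)>\tfrac12.
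\end{equation*}
These balls lie in $B(p,s')$. For fixed $k$ they have bounded overlap, by
(\ref{doubling}). Hence $n_k\le c\,\E(s')$ for such $k$. For the remaining
$k$ we have $2^k\le2\Lambda/\mu$. It follows that
\begin{equation}
\sum_{i\in J}r_i\le c\,\mu^{-3}
+c\sum_{k\ge1}\min\left(8^k,\,2^{-k}\E(s')\right)
\le c\,\mu^{-3}+c\,\E(s')^{3/4}. \label{radii}
\end{equation}

We apply Proposition \ref{Level} to $K=\overline{B(p,\rho)}$, where
$s\le\rho\le s+\mu/4$. If $i\in I$, then $|d(p,x_i)-\rho|\le2r_i$, and in
particular $i\in J$. Averaging over $\rho$, we may choose it so that
\begin{equation*}
\#I\le\frac{16}\mu\sum_{i\in J}r_i.
\end{equation*}
The resulting domain satisfies $B(p,s)\subset\Omega\subset B(p,s+\mu/3)$. So
it is covered by the balls $B_i$ with $i\in J$. By the Ricci bound in
(\ref{scale}),
\begin{equation*}
\int_\Omega|\Ric|^2\le c\sum_{i\in J}r_i^{-2}\,\V(B_i)
\le c\sum_{i\in J}r_i.
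\end{equation*}

Either $\Omega=M$, or each component of $\Omega$ meets $\Sigma$. Thus
$b_0(\Omega)+b_4(\Omega)\le2+b_0(\Sigma)$. In the exact sequence
\begin{equation*}
H^2(\Omega,\Sigma)\to H^2(\Omega)\to H^2(\Sigma),
\end{equation*}
the first map has rank $\beta(\Omega\setminus\Sigma)\le\beta$. So
$b_2(\Omega)\le\beta+b_2(\Sigma)$, and (\ref{Betti}) gives
$\chi(\Omega)\le\beta+2+c\,\#I$. Now (\ref{GB}) yields
\begin{equation*}
\E(s)\le\chi(\Omega)+c\int_\Omega|\Ric|^2+c\,\#I
\le\beta+2+\frac c\mu\sum_{i\in J}r_i.
\end{equation*}
Together with (\ref{radii}), this proves (\ref{iterate}).

By Young's inequality, $\E(s)\le\beta+c\,\mu^{-4}+\frac1{32}\E(s')$. We
iterate this along $s_j=1-2^{-j-2}$, $j\ge0$. Since $\E(1)$ is finite,
\begin{equation*}
\E\left(\tfrac34\right)\le\sum_{j\ge0}32^{-j}\left(\beta+c\,16^j\right)
\le c\,(1+\beta).
\end{equation*}
The theorem follows from (\ref{iterate}) with $s=\frac12$ and $s'=\frac34$.
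\end{proof}

\section{Immortal flows}

It remains to prove Theorem \ref{Immortal}. We may assume that $A\ge2$. Let
$\Ric^\circ$ be the traceless Ricci tensor. The next lemma is standard;
compare \cite{FZZ}.

\begin{lemma}
\label{Traceless}Under the hypotheses of Theorem \ref{Immortal},
\begin{equation*}
\int_1^\infty\left(\int_M|\Ric^\circ|^2\right)\frac{dt}t<\infty.
\end{equation*}
\end{lemma}

\begin{proof}
By the maximum principle, $S\ge-2/t$. So $P=S+2/t$ satisfies
$0\le P\le2A/t$. Let $v(t)=t^{-2}\V_t(M)$ and $y(t)=t^{-1}\int_MP$. Then
$tv'=-y$. Hence $\int_1^\infty y\,dt/t\le v(1)$, and $0\le y\le2A\,v(1)$ for
$t\ge1$. From $\Box S=2|\Ric^\circ|^2+\frac12S^2$ we get
\begin{equation*}
2\int_M|\Ric^\circ|^2=ty'+y+\frac12\int_MP^2\le ty'+(1+A)\,y.
\end{equation*}
Now divide by $t$ and integrate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Immortal}]
At each time, the Gauss--Bonnet--Chern formula gives
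\begin{equation}
\int_M|\Rm|^2=32\pi^2\chi(M)+4\int_M|\Ric^\circ|^2. \label{closed}
\end{equation}
In particular, $\chi(M)\ge0$ by Lemma \ref{Traceless}. Let $m$ be the
integer part of $\frac43\chi(M)$, and let $\delta=1/(m+2)$. Since
$3(m+1)\ge4\chi(M)+1$,
\begin{equation}
(m+1)(24\pi^2-\delta)>32\pi^2\chi(M)+\delta. \label{count}
\end{equation}
Let $C=C(\delta)\ge1$ be the constant in Theorem \ref{Main}. Put
$r=\rho\sqrt t$, where $\rho>0$ is fixed so that $2A\rho^2\le1$ and
$(L+2)\rho\le\eta$.

For all large $t$, Lemma \ref{Traceless} and (\ref{closed}) provide a time
$s\in[t,t+r^2/C]$ at which $\int_M|\Rm|^2\le32\pi^2\chi(M)+\delta$. At this
time, choose a maximal family of disjoint balls $B_s(q_j,r)$, on each of
which the integral of $|\Rm|^2$ exceeds $24\pi^2-\delta$. By (\ref{count}),
there are at most $m$ of them.

Suppose that $d_t(x,q_j)\ge\eta\sqrt t$ for all $j$. On $[s-r^2,s]$ we have
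$|S|\le2A/t\le r^{-2}$. So the rescaled form of (\ref{shrink}) gives
\begin{equation*}
d_s(x,q_j)\ge d_t(x,q_j)-Lr\ge2r.
\end{equation*}
By maximality, the integral of $|\Rm|^2$ over $B_s(x,r)$ is at most
$24\pi^2-\delta$. Since $s-r^2/C\le t\le s$, Theorem \ref{Main} gives
$|\Rm|(x,t)\le C/(\rho^2t)$, as required.
\end{proof}

\end{document}
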